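\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage{fullpage}
\usepackage{hyperref}

\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}

\newcommand{\new}[1]{{\em #1}}
\newcommand{\set}[2]{\left\{#1\mid\,#2\right\}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rmax}{\R_{\max}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\uvector}{\mathrm{e}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\Sign}{\textsc{Sign}}

\title{Tropical half-spaces and linear programming in strongly quasi-polynomial time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a linear program with $m$ constraints and $d$ unknowns can be solved deterministically with $2^{O(\log^2(m+d))}$ arithmetic operations and comparisons, whatever its real coefficients. For rational data, the intermediate numbers have polynomial size. The algorithm works with tropical half-spaces containing the logarithmic image of a classical polyhedral cone. We prove that such half-spaces can be produced on demand, and that all their coefficients are, up to a bounded error, signed sums of polynomially many of them. We also show that a polynomial time oracle algorithm for approximate fixed points of sup-norm nonexpansive maps would give a positive answer to Smale's ninth problem.
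\end{abstract}

\maketitle

\section{Introduction}

Tropical convexity is what remains of classical convexity when only the orders of magnitude of the coordinates are kept. This limit was studied by Briec and Horvath~\cite{BH04}, and by Develin and Yu~\cite{DY07} in terms of Puiseux series. Gaubert and Katz~\cite{GK11} gave an account of the tropical Minkowski-Weyl theorem and investigated the half-spaces by which a tropical polyhedron can be represented. Their description of the polar shows that it is enough to use inequalities which bound one coordinate by a maximum of translates of the others. Akian, Gaubert, and Guterman~\cite{AGG12} then proved that finding the coordinates which can be finite in a system of such inequalities amounts to solving a mean payoff game.

One of the main reasons for comparing tropical and classical polyhedra is the ninth problem of Smale~\cite{Smale98}. It asks whether a system of linear inequalities over the reals can be decided with a number of arithmetic operations that is polynomial in the dimensions of the system.

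The number of operations of the ellipsoid method~\cite{Kha79} grows with the bit length of the data. Tardos~\cite{Tar86} removed the dependence on the right-hand side and on the objective, and Vavasis and Ye~\cite{VY96} obtained a bound involving only the dimensions and a condition number of the matrix. Strongly polynomial algorithms are known in special cases, such as the programs with two non-zero entries per row or per column~\cite{DKNOV24}. For general programs, the best bounds in terms of the dimensions alone appear to be the randomized subexponential bounds of Kalai~\cite{Kal92} and of Matou\v{s}ek, Sharir, and Welzl~\cite{MSW96}, later refined in~\cite{HZ15}. The known deterministic bounds are exponential, see~\cite{Chan18}.

Tropical methods have mostly served to explain why the problem is difficult. Allamigeon, Benchimol, Gaubert, and Joswig showed that a polynomial simplex method with a combinatorial pivoting rule would solve mean payoff games~\cite{ABGJ14}, and that log-barrier interior point methods are not strongly polynomial~\cite{ABGJ18}.

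The present paper goes in the opposite direction: it uses the external representation of tropical cones to solve classical linear programs.

Such a transfer has become worth seeking, because a deterministic quasi-polynomial algorithm for mean payoff games was recently obtained in~\cite{OAI26}, and one for contractions in the sup-norm by Soleymani and Farina~\cite{SF26}. There are two obstacles. First, owing to cancellations, the logarithmic image of a cone is not described by the tropicalization of its defining constraints, so no explicit game is at hand (Example~\ref{ex-cancel}). Second, the bounds for games depend on the bit length of the weights, which here are logarithms of arbitrary real numbers. When the weights are listed in advance, the rounding method of Frank and Tardos~\cite{FT87} removes this dependence. Here, the weights come from an exponentially large family and are only discovered during the computation.

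Our main result, Theorem~\ref{th-main} below, overcomes both obstacles. It states that a linear program with $m$ constraints and $d$ unknowns can be solved deterministically with $2^{O(\log^2(m+d))}$ arithmetic operations and comparisons, and with numbers of polynomial size when the data are rational. The bound is quasi-polynomial, so it does not settle Smale's problem. However, the reduction on which it rests (Theorem~\ref{th-reduction}) is strongly polynomial.

In Section~\ref{sec-cuts}, we attach tropical half-spaces to a linear subspace and to its orthogonal complement, and we show how to compute one which excludes a given point (Proposition~\ref{prop-cut}). This is a variant of the basic procedure of Chubanov~\cite{Chu15}, adapted to points whose exponentials cannot be computed. In Section~\ref{sec-coef}, we show that the coefficients of these half-spaces are approximately generated by $O(n^2\log n)$ of them, where $n$ is the ambient dimension (Proposition~\ref{prop-few}). This is what allows us to apply the method of~\cite{FT87} without knowing the coefficients.

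Section~\ref{sec-sign} solves the tropical search problem which results. The principle used there is not new. Quasi-polynomial recursions with a budget for each player go back to Parys~\cite{Par19}, see also~\cite{LPSW22}. To our knowledge, the credit for adapting them to numerical problems, by a recursion on the scale and on weights attached to the coordinates, belongs to~\cite{OAI26}. We give a complete proof, because we need a version in which only signs are observed. The pieces are assembled in Section~\ref{sec-lp}. In the last section, we show that Smale's problem reduces to a fixed point problem for nonexpansive maps (Theorem~\ref{th-fixed}).

\section{Tropical half-spaces associated with a linear subspace}\label{sec-cuts}

We write $\rmax:=\R\cup\{-\infty\}$, and all the operations are written with the classical notation. Logarithms are in base $2$ and act entrywise on vectors, with $\log 0=-\infty$. The \new{support} of $v\in\rmax^n$ is the set $\supp v$ of the indices of its finite entries. We denote by $\|\cdot\|$ the sup-norm and by $\uvector^i$ the $i$-th classical unit vector. Throughout, $n\geq 2$ and
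\[
\kappa:=\lceil\log n\rceil+1\;,\qquad \Delta:=\kappa+18\;.
\]

We use the real number model of~\cite{BSS89}. The \new{time} of an algorithm is its number of additions, subtractions, multiplications, divisions and comparisons, and the only constants are rational. An ordinary bit computation can be simulated in this model with a polynomial overhead.

Logarithms cannot be evaluated in this model, but they can be compared. A \new{formal logarithm} is an expression $\sum_t r_t\log g_t$, where the $r_t$ are rational and the $g_t$ are positive reals held in memory. Its \new{length} is the total bit length of the $r_t$. Every rational number $r=r\log 2$ is a formal logarithm. After clearing the denominators of the $r_t$, finding the sign of a formal logarithm means comparing a product of integer powers of the $g_t$ with $1$. By repeated squaring, this takes a time polynomial in the length.

Let $A\in\R^{m\times n}$ be a matrix of rank $m$, and let $L$ be its kernel. We denote by $L_+$ the cone of the non-negative vectors of $L$, and by $P(L)$ the set of the indices $i$ such that $x_i>0$ for some $x\in L_+$. By the complementarity theorem of Tucker~\cite{Tuc56}, the sets $P(L)$ and $P(L^\perp)$ form a partition of $\{1,\dots,n\}$. The \new{support problem} consists in computing this partition from $A$.

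A \new{cut for $L$ with head $i$} is a vector $s\in L^\perp$ such that $s_i>0$. Setting $J:=\set{j}{s_j<0}$, we call \new{coefficients} of the cut the numbers $\alpha_j:=\log|s_j/s_i|$, for $j\in J$. The cut determines the tropical half-space
\[
\sH:=\Big\{v\in\rmax^n\;\Big|\; v_i\leq \log n+\max_{j\in J}(\alpha_j+v_j)\Big\}\;,
\]
an empty maximum being $-\infty$. We say that the cut is \new{deep} at $w\in\R^n$ if
\begin{equation}\label{e-deep}
\alpha_j+w_j-w_i\leq-\Delta\qquad\text{for all } j\in J\;.
\end{equation}
In this case $w\notin\sH$. Cuts for $L^\perp$ are defined by exchanging $L$ and $L^\perp$.

\begin{lemma}\label{lem-valid}
The half-space of a cut for $L$ contains $\log x$ for all $x\in L_+$.
\end{lemma}

\begin{proof}
Since $s\cdot x=0$ and $x\geq0$, we have $s_ix_i\leq\sum_{j\in J}|s_j|x_j\leq n\max_{j\in J}|s_j|x_j$ when $J\neq\emptyset$, and $x_i=0$ when $J=\emptyset$.
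\end{proof}

\begin{example}\label{ex-cancel}
Let $L\subset\R^3$ be defined by $x_1=x_2$ and $x_1+x_3=(1+\theta)x_2$, where $\theta\neq0$ is small. The logarithms of the absolute values of the non-zero entries of the matrix are all close to $0$. Nevertheless, $(0,-\theta,1)$ is a cut with head $3$. When $\theta>0$, it has the coefficient $\log\theta$, and $P(L)=\{1,2,3\}$. When $\theta<0$, it has no coefficient, and $P(L)=\emptyset$.
\end{example}

The existence of deep cuts comes from an approximate form of complementarity.

\begin{lemma}\label{lem-alt}
Let $E\subset\R^n$ be a linear subspace, $1\leq i\leq n$, $0<\eta\leq1$ and $R:=4/\eta$. Then, there is a vector $z\in E\cup E^\perp$ such that $z_i\geq1$ and $-\eta\leq z_j\leq R$ for all $j$.
\end{lemma}

\begin{proof}
Suppose that $E$ contains no such vector. Then, the maximum of $x_i$ over $E\cap[-\eta,R]^n$ is less than $1$. By linear programming duality, there exists $s\in E^\perp$ such that $t:=\uvector^i-s$ satisfies $\sum_j\max(Rt_j,-\eta t_j)<1$. The terms of this sum are non-negative, so $-1/\eta<t_j<1/R$ for all $j$. Hence $z:=2s$ is suitable.
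\end{proof}

We say that a real number has \new{complexity at most $\tau$} if it can be written as $f(A)/f'(A)$, with $f'(A)\neq0$, where $f$ and $f'$ are integer polynomials in the entries of $A$, each of degree at most $\tau$ and with a sum of absolute values of coefficients at most $2^\tau$. The sum, the product and the quotient of numbers of complexities at most $\tau$ and $\tau'$ have complexity at most $\tau+\tau'+1$.

\begin{proposition}\label{prop-cut}
Given $A$, an index $i$, and a vector $w\in\R^n$ of formal logarithms, one can compute either a cut for $L$ with head $i$ which is deep at $w$, or a cut for $L^\perp$ with head $i$ which is deep at $-w$. The time is polynomial in $n$ and in the length of $w$. Every coefficient of the cut is the logarithm of a number of complexity at most $\tau(n)$, where $\tau$ is a fixed polynomial.
\end{proposition}

\begin{proof}
We may assume that $w_i=0$. For $x\in L$ and $s\in L^\perp$, set $\bar x_j:=2^{-w_j}x_j$ and $\bar s_j:=2^{w_j}s_j$. These scaled vectors only appear in the analysis. Let $\eta:=2^{-\Delta-2}$ and $R:=4/\eta$, and let $\varepsilon$ be the largest power of two such that $n2^{n+2}R\varepsilon\leq\eta$.

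We first choose a basis. Apply Gaussian elimination to the rows of $A$ in order, taking as pivot in the current row $(a_j)$ a column $p$ which maximizes $\log|a_p|+w_p$. Let $B$ be the set of the pivot columns, $N$ its complement, and $T:=A_B^{-1}A_N$. The entries of $T$ are quotients of minors of $A$. With $\bar T_{pq}:=2^{w_q-w_p}T_{pq}$, the subspaces $L$ and $L^\perp$ are respectively given by
\[
\bar x_B=-\bar T\bar x_N\qquad\text{and}\qquad \bar s_N=\bar T^{\top}\bar s_B\;.
\]
Multiply the column $j$ of the echelon form of $A$ by $2^{w_j}$, and divide each row by its pivot. The resulting matrix $U$ has entries in $[-1,1]$, the block $U_B$ is unit triangular, and $\bar T=U_B^{-1}U_N$. Back substitution shows that $|\bar T_{pq}|\leq2^n$.

Let $\tilde T$ be obtained by rounding the entries of $\bar T$ towards zero to multiples of $\varepsilon$. This matrix is computed by binary search, comparing formal logarithms. Its entries are rational with $O(n)$ bits. Let $E:=\set{x}{x_B=-\tilde Tx_N}$. The vector $z$ of Lemma~\ref{lem-alt} is a solution of one of two rational systems of linear inequalities whose size is polynomial in $n$. So, we can find such a $z$, with polynomially many bits, by Khachiyan's algorithm~\cite{Kha79}.

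Consider the graph on $\{1,\dots,n\}$ with an edge $pq$ whenever $\tilde T_{pq}\neq0$, and let $C$ be the connected component of $i$. Setting to zero the entries of $z$ outside $C$ preserves the properties of $z$, so we assume that they are zero. For $j\in C$, follow a simple path from $i$ to $j$. On each edge, we have $2^{w_q-w_p}=|\bar T_{pq}|/|T_{pq}|$ and $\varepsilon\leq|\bar T_{pq}|\leq1/\varepsilon$. Hence $2^{w_j}=\Pi_j\theta_j$, where $\Pi_j$ is a known product of fewer than $n$ numbers $|T_{pq}|^{\pm1}$, and $\varepsilon^n\leq\theta_j\leq\varepsilon^{-n}$. Approximating $\theta_j$ by a multiple of $\varepsilon^{n+1}$, again by binary search, we compute a number $d_j$ such that
\[
|2^{-w_j}d_j-1|\leq\varepsilon\;.
\]
It is the product of $\Pi_j$ by a rational number with $O(n^2)$ bits.

Assume that $z\in E^\perp$, so that $z_N=\tilde T^\top z_B$. Define $s\in L^\perp$ by $s_p:=z_p/d_p$ for $p\in B\cap C$, $s_p:=0$ for $p\in B\setminus C$, and $s_N:=T^\top s_B$. For $p\in B$ we have $|\bar s_p-z_p|\leq2R\varepsilon$, and for $q\in N$,
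\[
|\bar s_q-z_q|\leq\sum_{p\in B}\big(|\bar T_{pq}|\,|\bar s_p-z_p|+|\bar T_{pq}-\tilde T_{pq}|\,|z_p|\big)\leq n(2^{n+1}+1)R\varepsilon\leq\eta\;.
\]
Thus $\bar s_i\geq1/2$ and $\bar s_j\geq-2\eta$ for all $j$. When $s_j<0$, we get $\alpha_j+w_j-w_i=\log|\bar s_j/\bar s_i|\leq\log(4\eta)=-\Delta$. So, $s$ is a cut for $L$ which is deep at $w$.

If $z\in E$, define $x\in L$ by $x_q:=z_qd_q$ for $q\in N\cap C$, $x_q:=0$ for $q\in N\setminus C$, and $x_B:=-Tx_N$. The same estimates give $\|\bar x-z\|\leq\eta$, so $x$ is a cut for $L^\perp$ which is deep at $-w$.

In both cases, every entry of the cut is a sum of at most $n$ terms. Each term is the product of at most $n$ entries of $T$, or inverses of such entries, by a rational number whose bit length is polynomial in $n$. This gives the bound on the complexity, which does not depend on $w$.
\end{proof}

\section{The coefficients of the half-spaces}\label{sec-coef}

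A \new{signed sum} of real numbers $\gamma_1,\dots,\gamma_k$ is a linear combination of them with coefficients in $\{-1,0,1\}$. We say that the sequence $\gamma_1,\dots,\gamma_k$ is \new{independent} if each $\gamma_t$ is at distance greater than $1$ from every signed sum of $\gamma_1,\dots,\gamma_{t-1}$, including the sum $0$.

The next proposition is the reason why the running time does not depend on the data. It can be seen as a quantitative form of the fact that algebraically dependent elements cannot have rationally independent valuations. An additive statement in the same spirit, due to Goemans, is used in~\cite{Rad92}.

\begin{proposition}\label{prop-few}
Whatever the matrix $A$, an independent sequence of logarithms of positive numbers of complexity at most $\tau(n)$ has $O(n^2\log n)$ terms.
\end{proposition}

\begin{proof}
Let $\tau:=\tau(n)$, and write $\gamma_t=\log(f_t(A)/f'_t(A))$ for $1\leq t\leq k$. For $S\subset\{1,\dots,k\}$, define
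\[
F_S:=\prod_{t\in S}f_t\;\prod_{t\notin S}f'_t\;.
\]
This is a polynomial of degree at most $k\tau$ in at most $n^2$ variables, with coefficients at most $2^{k\tau}$ in absolute value. To each of the $2^{2^k}$ families of subsets $S$, associate the sum of the corresponding $F_S$. Such a sum is described by at most $(k\tau+1)^{n^2}$ integer coefficients, each at most $2^{k\tau+k}$ in absolute value. Suppose that
\begin{equation}\label{e-count}
2^k>(k\tau+k+2)(k\tau+1)^{n^2}\;.
\end{equation}
Then, two different families have the same sum. So, there is an identity $\sum_S\epsilon_SF_S=0$, where the $\epsilon_S\in\{-1,0,1\}$ are not all zero.

The numbers $F_S(A)$ are non-zero, and $\log|F_S(A)|-\sum_{t\in S}\gamma_t$ does not depend on $S$. By independence, the sums of the $\gamma_t$ over two distinct subsets differ by more than $1$, as one sees by considering the largest index in their symmetric difference. Hence, any two of the numbers $|F_S(A)|$ differ by a factor greater than $2$. In $\sum_S\epsilon_SF_S(A)$, the term of largest absolute value therefore exceeds all the others together, which is a contradiction. Thus~\eqref{e-count} fails, and this implies that $k=O(n^2\log n)$.
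\end{proof}

We shall replace the coefficients by small integers, by writing them in a positional system and then shrinking the gaps between the positions.

A \new{scale system} consists of real numbers $\mu_0=1,\mu_1,\dots,\mu_r$ and of integers $H_0,\dots,H_r\geq\Delta$ such that, setting $\beta_l:=2nH_l$, we have
\[
\mu_{l+1}\geq\beta_l\mu_l\qquad\text{for } 0\leq l<r\;.
\]
We define the integers $M_0:=1$ and $M_{l+1}:=\beta_lM_l$ for $0\leq l\leq r$. For a vector of digits $z=(z_0,\dots,z_r)\in\Z^{r+1}$, we write $z\cdot\mu:=\sum_{l\leq r}z_l\mu_l$ and $z\cdot M:=\sum_{l\leq r}z_lM_l$. A real number $\alpha$ is \new{represented} by $e\in\Z^{r+1}$ if
\[
|\alpha-e\cdot\mu|\leq1/2\qquad\text{and}\qquad|e_l|\leq H_l\quad\text{for }0\leq l\leq r\;.
\]

\begin{lemma}\label{lem-digits}
Let $z\in\Z^{r+1}$ be such that $|z_l|<\beta_l$ for all $l<r$. Then, $z\cdot\mu$ and $z\cdot M$ have the same sign. If moreover $|z_r|<\beta_r$, then $|z\cdot M|<M_{r+1}$.
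\end{lemma}

\begin{proof}
We have
\begin{equation}\label{e-tele}
\sum_{l'<l}(\beta_{l'}-1)\mu_{l'}\leq\sum_{l'<l}(\mu_{l'+1}-\mu_{l'})=\mu_l-1\;,
\end{equation}
and likewise $\sum_{l'<l}(\beta_{l'}-1)M_{l'}=M_l-1$. So, both numbers have the sign of the non-zero digit of highest index. The last assertion is the case $l=r+1$ of the second formula.
\end{proof}

\begin{lemma}\label{lem-expand}
Given $y\in\Z^n$, one can compute in polynomial time vectors $c^1,\dots,c^n\in\Z^{r+1}$ such that $c^i\cdot M=y_i$, and $|c^i_l-c^j_l|\leq\beta_l-2H_l$ for all $i,j$ and all $l<r$.
\end{lemma}

\begin{proof}
If $r=0$, take $c^i_0:=y_i$. Otherwise, the residues of the $y_i$ modulo $\beta_0$ divide a circle of length $\beta_0$ into at most $n$ arcs, one of which has length at least $\beta_0/n=2H_0$. Cutting the circle along this arc, we obtain integers $c^i_0\equiv y_i\pmod{\beta_0}$ which lie in an interval of length $\beta_0-2H_0$ contained in $[0,2\beta_0]$. We repeat this construction with the integers $(y_i-c^i_0)/\beta_0$ and the modulus $\beta_1$, and so on. The last quotients are the digits $c^i_r$.
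\end{proof}

The following lemma is a form of the decomposition of Frank and Tardos~\cite{FT87}. It relies on the algorithm of Lenstra, Lenstra, and Lov\'asz~\cite[Prop.~1.39]{LLL82}: given $\xi\in\mathbb{Q}^k$ and a rational $0<\varepsilon<1$, one can find in polynomial time $p\in\Z^k$ and an integer $1\leq q\leq2^{k^2}\varepsilon^{-k}$ such that $\|q\xi-p\|\leq\varepsilon$.

\begin{lemma}\label{lem-scale}
Given formal logarithms $\gamma_1,\dots,\gamma_k$, one can compute a scale system in which every number at distance at most $1$ from a signed sum of $\gamma_1,\dots,\gamma_k$ can be represented. The $\mu_l$ are formal logarithms, and $\log M_{r+1}$ is bounded by a polynomial in $k$ and $n$. One can also decide whether a given formal logarithm can be represented in this system. Both computations take a time polynomial in $n$ and in the length of their input.
\end{lemma}

\begin{proof}
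Let $\nu:=2n(k+1)\Delta$ and $Q:=2^{k^2}(4\nu)^k$. Start with the vector $\rho:=(\gamma_1,\dots,\gamma_k)$, and perform the following step as long as $\|\rho\|>2\nu Q$. By binary search, find a rational vector $\xi$ at distance at most $1/(4\nu Q)$ from $\rho/\|\rho\|$. Applying~\cite{LLL82} with $\varepsilon=1/(4\nu)$, we get $p\in\Z^k$ and $1\leq q\leq Q$ such that
\[
\big\|\,q\rho/\|\rho\|-p\,\big\|\leq1/(2\nu)\;.
\]
Record $p$, $q$ and $\mu:=\|\rho\|/q$, and replace $\rho$ by $\rho-\mu p$.

In this step $\|p\|\leq q$ and $\mu>2\nu$, and the new vector $\rho$ has norm at most $\mu/(2\nu)$. If an entry of $\rho$ was equal to $0$ or to $\pm\|\rho\|$, the corresponding entry of $q\rho/\|\rho\|$ is an integer, so it equals that of $p$, and the new entry of $\rho$ is zero. Hence, there are $r\leq k$ steps. All the numbers involved are combinations of the $\gamma_t$ with rational coefficients of polynomial bit length.

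Number the recorded data $p^l,q_l,\mu_l$ from $l=1$ for the last step to $l=r$ for the first one. Let $\mu_0:=1$ and $q_0:=\lfloor\|\rho\|\rfloor+1\leq2\nu Q+1$, where $\rho$ is the final vector. Set $H_l:=(k+1)\Delta q_l$, so that $\beta_l=\nu q_l$. For $1\leq l<r$ we have $q_l\mu_l\leq\mu_{l+1}/(2\nu)$, and if $r\geq1$, then $q_0\leq\mu_1/(2\nu)+1\leq\mu_1/\nu$. Thus we have a scale system, and the bound on $\log M_{r+1}$ is clear. Since
\[
(\gamma_1,\dots,\gamma_k)=\rho+\sum_{l=1}^r\mu_lp^l\;,
\]
a number at distance at most $1$ from a signed sum is of the form $\theta+\sum_{l\geq1}e_l\mu_l$, where the $e_l$ are integers, $|e_l|\leq kq_l$, and $|\theta|\leq kq_0+1$. Rounding $\theta$ gives a representation.

To test a number $\alpha$, choose successively, for $l=r,\dots,0$, an integer $e_l\in[-H_l,H_l]$ such that $e_l\mu_l$ is closest to $\alpha-\sum_{l'>l}e_{l'}\mu_{l'}$, using binary search. Then check whether $|\alpha-e\cdot\mu|\leq1/2$. As $H_l\leq(\beta_l-1)/3$, it follows from~\eqref{e-tele} that $1/2+\sum_{l'<l}H_{l'}\mu_{l'}<\mu_l/2$ for $l\geq1$. So, if $\alpha$ has a representation, its digits of index $l\geq1$ are the ones chosen, and the check succeeds.
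\end{proof}

\section{Recovering supports from signs}\label{sec-sign}

In this section, the vectors of $\rmax^n$ are assumed to have a non-empty support. The \new{spread} of such a vector is the largest difference between two of its finite entries. For $D\geq0$, we set
\[
K(v,D):=\Big\{i\;\Big|\;v_i\geq\max_jv_j-D\Big\}\;.
\]

Consider an oracle which answers every query $y\in\Z^n$ by a vector $\sigma\in\{-1,+1\}^n$. We say that $v\in\rmax^n$ is a \new{primal witness} of a computation if $\sigma_i=+1$ for all $i\in K(v-y,16)$, for every query $y$ made in this computation and its answer $\sigma$. We say that $u\in\rmax^n$ is a \new{dual witness} if, likewise, $\sigma_i=-1$ for all $i\in K(u+y,16)$. Nothing is required of the other signs.

In the \new{sign problem}, we are given $n$, a power of two $D\geq1$, and an arbitrary oracle, which may be queried at points $y$ such that $\|y\|\leq6D$. We must output a sign vector which is equal to $+1$ on the support of every primal witness of spread at most $D$, and to $-1$ on the support of every dual witness of spread at most $D$.

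We solve it by a recursive procedure $\Sign(y,D,a,b)$. Here $y\in\Z^n$, $D$ is a power of two, and $a,b$ are positive rational vectors such that the product $\pi:=a_ib_i$ does not depend on $i$. We write $a(S):=\sum_{i\in S}a_i$.

\begin{enumerate}
\item If $\pi>1$, return the sign $+1$ for the indices $i$ such that $a_i\leq1$, and $-1$ for the others.
\item If $D\leq16$, query $y$ and return the answer. Otherwise, set $\delta:=D/32$ and $y':=y$.
\item Compute $\sigma:=\Sign(y',\delta,a,\frac43b)$, and subtract $\delta$ from every $y'_i$ such that $\sigma_i=-1$ and $y'_i>y_i-3D$. Repeat this step until it leaves $y'$ unchanged.
\item Compute $\sigma:=\Sign(y',\delta,\frac43a,b)$, and add $\delta$ to every $y'_i$ such that $\sigma_i=+1$ and $y'_i<y_i+3D$. Repeat this step until it leaves $y'$ unchanged.
\item Compute $\sigma:=\Sign(y',D/2,a,b)$. Set $(a'_i,b'_i):=(\frac23a_i,2b_i)$ if $\sigma_i=+1$, and $(a'_i,b'_i):=(2a_i,\frac23b_i)$ if $\sigma_i=-1$.
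\item Compute $\sigma':=\Sign(y,D,a',b')$. For each $i$, return $+1$ if $y'_i>y_i+D$, return $-1$ if $y'_i<y_i-D$, and return $\sigma'_i$ otherwise.
\end{enumerate}

The differences $y'_i-y_i$ are multiples of $\delta$, so $\|y'-y\|\leq3D$ at all times. Steps~(3) and~(4) make at most $96n+1$ and $192n+1$ calls, respectively. The call of step~(5) keeps $\pi$ and halves $D$. Every other call multiplies $\pi$ by $4/3$ and does not increase $D$. Hence, the procedure terminates.

\begin{lemma}\label{lem-sign}
Consider an execution of $\Sign(y,D,a,b)$.
\begin{enumerate}
\item[(i)] If $v$ is a primal witness and $a(K(v-y,16D))\leq1$, the output is $+1$ on $K(v-y,D)$.
\item[(ii)] If $u$ is a dual witness and $b(K(u+y,16D))\leq1$, the output is $-1$ on $K(u+y,D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We argue by induction on the tree of the calls. Suppose that the procedure returns in step~(1). In case~(i), every $i\in K(v-y,D)$ satisfies $a_i\leq1$. In case~(ii), every $i\in K(u+y,D)$ satisfies $b_i\leq1$, and so $a_i>1$. If it returns in step~(2), the result follows from the definition of a witness. Assume now that all the steps are executed.

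(i) Let $K^*:=K(v-y,16D)$ and $\varphi(y'):=\max_j(v_j-y'_j)$. Since $\|y'-y\|\leq3D$, we always have
\[
K(v-y',8D)\subset K(v-y,14D)\subset K^*\;.
\]
Therefore, the induction hypothesis applies to all the calls of steps~(3) and~(5). In step~(3), the entries which are decreased are thus outside $K(v-y',\delta)$, so $\varphi(y')$ does not change. In step~(4), it cannot increase. Let $y'$ now denote the final point, and let $S:=K(v-y',D/2)=K(v-y',16\delta)$. We have $\varphi(y')\leq\varphi(y)$, and for all $i\in K(v-y,D)$,
\begin{equation}\label{e-move}
y'_i\geq v_i-\varphi(y')\geq y_i-D+\varphi(y)-\varphi(y')\;.
\end{equation}

Assume that $a(S)\leq3/4$. Then, the induction hypothesis applies to the last call of step~(4), which was made at $y'$. An index $j$ attaining $\varphi(y')$ received the sign $+1$ and was not moved, so $y'_j=y_j+3D$. Hence $\varphi(y')\leq\varphi(y)-3D$. By~\eqref{e-move}, $y'_i\geq y_i+2D$ for all $i\in K(v-y,D)$, and the output is $+1$ on this set.

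Assume that $a(S)>3/4$. The vector $\sigma$ of step~(5) is equal to $+1$ on $S\subset K^*$, so
\[
a'(K^*)\leq\tfrac23a(S)+2\big(1-a(S)\big)<1\;.
\]
By the induction hypothesis, $\sigma'$ is equal to $+1$ on $K(v-y,D)$. By~\eqref{e-move}, $y'_i\geq y_i-D$ on this set, so the output is $+1$ on it.

(ii) Let $\psi(y'):=\max_j(u_j+y'_j)$ and $S(y'):=K(u+y',D/2)$. As above, the induction hypothesis applies to all the calls of steps~(4) and~(5). Step~(3) does not increase $\psi(y')$. If $b(S(y'))\leq3/4$ at the end of step~(3), the induction hypothesis applies to the last call of this step, and an index $j$ attaining $\psi(y')$ satisfies $y'_j=y_j-3D$. So, at the end of step~(3),
\begin{equation}\label{e-alt}
\psi(y')\leq\psi(y)-3D\qquad\text{or}\qquad b(S(y'))>3/4\;.
\end{equation}
In step~(4), the entries which are increased are outside $K(u+y',\delta)$. So $\psi(y')$ does not change, and $S(y')$ can only grow. Thus~\eqref{e-alt} still holds at the final point, together with $\psi(y')\leq\psi(y)$. For $i\in K(u+y,D)$, we have $y'_i\leq y_i+D+\psi(y')-\psi(y)$. In the first case of~\eqref{e-alt}, this gives $y'_i\leq y_i-2D$, and the output is $-1$. In the second case, the vector $\sigma$ of step~(5) is equal to $-1$ on $S(y')$, so $b'(K(u+y,16D))<1$ by the same computation as in~(i). Then $\sigma'_i=-1$ and $y'_i\leq y_i+D$, and the output is again $-1$.
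\end{proof}

\begin{theorem}\label{th-sign}
The sign problem with $D=2^k$ can be solved with $(n(k+1))^{O(\log n)}$ queries and bit operations, in a space polynomial in $n$ and $k$.
\end{theorem}

\begin{proof}
Call $\Sign(0,D,a,b)$ with $a_i=b_i=1/n$. If $v$ has spread at most $D$, then $K(v,D)=\supp v$, so the output is correct by Lemma~\ref{lem-sign}. Along a chain of nested calls, the first argument moves by at most three times the current value of $D$, and only when this value is at least halved. So, all the queries satisfy $\|y\|\leq6D$.

Let $C(k,h)$ be the largest total number of calls in an execution where $D\leq2^k$ and $(4/3)^h\pi>1$. We have $C(k,0)=C(0,h)=1$ and
\[
C(k,h)\leq1+C(k-1,h)+(288n+3)\,C(k,h-1)\;.
\]
It follows that $C(k,h)\leq300n(k+1)\,C(k,h-1)$, and so $C(k,h)\leq(300n(k+1))^h$. Initially $\pi=1/n^2$, so we can take $h=O(\log n)$. The depth of the recursion is at most $k+h$, and all the numbers have $O(k+\log n)$ bits.
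\end{proof}

\section{The arithmetic complexity of linear programming}\label{sec-lp}

Fix the matrix $A$ and a scale system, and let $D$ be the smallest power of two such that $D\geq M_{r+1}$. We define an oracle for the sign problem as follows. Given a query $y$, compute the vectors $c^1,\dots,c^n$ of Lemma~\ref{lem-expand}, and set
\[
w_i:=c^i\cdot\mu\;.
\]
For each $i$, apply Proposition~\ref{prop-cut} to $i$ and $w$. Answer $\sigma_i:=-1$ if the result is a cut for $L$, and $\sigma_i:=+1$ if it is a cut for $L^\perp$.

The next proposition shows that the scale system need not describe $L$. It only has to represent the coefficients which are actually met.

\begin{proposition}\label{prop-transfer}
Suppose that an algorithm for the sign problem is run with this oracle, and that all the coefficients of the cuts computed during the run can be represented in the scale system. Then, the output is equal to $+1$ on $P(L)$ and to $-1$ on $P(L^\perp)$.
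\end{proposition}

\begin{proof}
Assume that $P:=P(L)$ is not empty. We construct a primal witness with support $P$ and spread at most $D$. Choose $x\in L_+$ which is positive on $P$, and let $v:=\log x$, so that $\supp v=P$.

Consider a cut for $L$ computed during the run, whose head $i$ belongs to $P$. By Lemma~\ref{lem-valid}, there is an index $j\in J\cap P$ such that $v_i\leq\log n+\alpha_j+v_j$. Let $e$ represent $\alpha_j$, and let $g\in\Z^{r+1}$ be obtained by adding $\kappa$ to the digit $e_0$. Then,
\begin{equation}\label{e-arc}
v_i\leq g\cdot\mu+v_j\qquad\text{and}\qquad|g_l|<2H_l\quad\text{for all }l\;.
\end{equation}
Draw an arc from $i$ to $j$ with label $g$ and weight $g\cdot M$. Doing this for each such cut, we get a digraph on $P$, possibly with parallel arcs.

Let $z$ be the sum of the labels along a simple path or a simple cycle. There are at most $n$ labels, so $|z_l|<\beta_l$ for all $l$. In the case of a cycle, \eqref{e-arc} gives $z\cdot\mu\geq0$, and so $z\cdot M\geq0$ by Lemma~\ref{lem-digits}. Thus, the digraph has no cycle of negative weight. For $i\in P$, let $\hat v_i$ be the smallest weight of a path starting from $i$, the empty path being allowed, and set $\hat v_i:=-\infty$ for $i\notin P$. By Lemma~\ref{lem-digits}, we have $-M_{r+1}<\hat v_i\leq0$ on $P$, so $\hat v$ has spread at most $D$. Moreover, $\hat v_i\leq g\cdot M+\hat v_j$ for every arc from $i$ to $j$ with label $g$.

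Now let $y$ be a query of the run, and let $i$ be such that $\sigma_i=-1$. We claim that $i\notin K(\hat v-y,16)$. This is clear if $i\notin P$. Otherwise, consider the arc, from $i$ to $j$ with label $g$, of the cut which produced this sign. Let $z$ be obtained by adding $17$ to the digit of index $0$ of $g+c^j-c^i$. For $l<r$, Lemma~\ref{lem-expand} gives
\[
|z_l|\leq H_l+\kappa+17+\beta_l-2H_l<\beta_l\;,
\]
because $H_l\geq\Delta$. Since the cut is deep at $w$, we get from~\eqref{e-deep} that
\[
z\cdot\mu\leq\alpha_j+\tfrac12+\kappa+17+w_j-w_i\leq-\tfrac12\;.
\]
By Lemma~\ref{lem-digits}, $z\cdot M=g\cdot M+17+y_j-y_i<0$. Therefore,
\[
\hat v_i-y_i\leq g\cdot M+\hat v_j-y_i<\hat v_j-y_j-17\;,
\]
which proves the claim. Hence $\hat v$ is a primal witness, and the output is $+1$ on $P(L)$.

If $P(L^\perp)$ is not empty, we apply the same argument to $L^\perp$, replacing $y$, $c^i$ and $w$ by their opposites. It yields a dual witness with support $P(L^\perp)$ and spread at most $D$.
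\end{proof}

\begin{theorem}\label{th-reduction}
Suppose that the sign problem with $D\leq2^k$ can be solved with at most $t(n,k)$ queries and bit operations. Then, the support problem can be solved in time $n^{O(1)}t(n,n^{O(1)})$. If the algorithm for the sign problem uses polynomial space and $A$ is rational, the same bound can be achieved with numbers whose size is polynomial in the size of $A$.
\end{theorem}

\begin{proof}
We maintain a list $\gamma_1,\dots,\gamma_k$ of coefficients of cuts, which is initially empty. A \new{phase} consists in computing the scale system of Lemma~\ref{lem-scale} for this list, and in running the algorithm for the sign problem with the above oracle. Each time a cut is computed, we test whether its coefficients can be represented. If one of them cannot, we append it to the list and start a new phase. If a run reaches its end, its output gives the partition $(P(L),P(L^\perp))$, by Proposition~\ref{prop-transfer}.

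By Lemma~\ref{lem-scale}, a coefficient which is appended is at distance greater than $1$ from all the signed sums of the previous ones. So, the list is always independent. By Propositions~\ref{prop-cut} and~\ref{prop-few}, it has $O(n^2\log n)$ terms, and this also bounds the number of phases. In every phase, $\log D$ and the lengths of the formal logarithms $\mu_l$ and $w_i$ are then polynomial in $n$. Thus, a query is answered and checked in time $n^{O(1)}$, which proves the first assertion.

Assume now that $A$ is rational. After clearing the denominators, we may suppose that it is an integer matrix. Let $\Lambda\geq1$ be the smallest power of two such that its entries are at most $2^\Lambda$ in absolute value. We perform the Gaussian eliminations as in~\cite{Edm67}, so that they only involve minors of $A$. Every number handled by the algorithm is then a product of polynomially many powers of numbers of polynomial complexity, with exponents of polynomial bit length, where ``polynomial'' refers to $n$. So, there is a fixed polynomial $p$ such that all these numbers have size at most $2^{p(n)}\Lambda$.

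Starting from $2$ and squaring at most $p(n)$ times, we either find $\Lambda$ and see that $\Lambda\leq2^{p(n)}$, or learn that $\Lambda>2^{p(n)}$. In the second case, all the sizes are at most $\Lambda^2$, as required.

In the first case, we use a single phase, with the scale system given by $r=0$ and $H_0:=\Delta+2\tau(n)\Lambda$. A coefficient of a cut is the logarithm of a quotient of two non-zero integers, each at most $2^{\tau(n)(1+\Lambda)}$ in absolute value. So it can be represented, no test is needed, and Proposition~\ref{prop-transfer} applies. We still have $\log D=n^{O(1)}$. Moreover, $w=y$ is now an integer vector with entries $O(n\tau(n)\Lambda)$. The numbers $2^{w_j}$ thus have polynomial size, and they are the only large powers needed in the proof of Proposition~\ref{prop-cut}.
\end{proof}

\begin{theorem}\label{th-main}
There is a deterministic algorithm which, given a linear program with $m$ constraints and $d$ unknowns over the reals, finds an optimal solution, or reports that the program is infeasible or unbounded, with
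\[
2^{O(\log^2(m+d))}
\]
arithmetic operations and comparisons. For rational data, the same bound is achieved with numbers whose size is polynomial in the size of the input.
\end{theorem}

\begin{proof}
By Theorems~\ref{th-sign} and~\ref{th-reduction}, the support problem is solved in time $2^{O(\log^2n)}$, with numbers of polynomial size in the rational case. A system $Cx=c$, $x\geq0$ is feasible if, and only if, the last index belongs to $P(L)$, where $L$ is the kernel of the matrix $(C,-c)$. Dependent rows can be discarded by Gaussian elimination. If the system is feasible, examine the columns of $C$ one after the other, and delete each column whose deletion preserves feasibility. The remaining columns are linearly independent, so a solution is obtained by solving a system of linear equations.

Every system of linear inequalities can be put in this form by splitting the unknowns and adding slack variables. We apply this first to the constraints of the program. If they are feasible, we apply it to the system made of the primal constraints, the dual constraints, and the equality of the two objectives. By duality, this system either yields an optimal solution or is infeasible, in which case the program is unbounded. All these systems have $O(m+d)$ rows and columns.
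\end{proof}

\begin{remark}
For fixed $m$ and $d$, the algorithm for real data is a finite computation tree with rational constants, and its correctness is a first-order statement. By Tarski's principle, the bound of Theorem~\ref{th-main} on the number of operations holds over every real closed field. In particular, it holds over the fields of Puiseux series used in~\cite{ABGJ14,ABGJ18}, with no assumption of tropical genericity.
\end{remark}

\section{Relation between Smale's problem and nonexpansive maps}

The only part of the above algorithm which is not polynomial is the procedure of Section~\ref{sec-sign}. We now show that it can be replaced by any oracle algorithm for a standard fixed point problem.

Let $G_R:=\{-R,\dots,R\}^n$. A map $F$ is \new{nonexpansive} if $\|F(y)-F(y')\|\leq\|y-y'\|$ for all $y,y'$ in its domain. A nonexpansive map from a non-empty subset of $G_R$ to $G_R$ extends to a nonexpansive self-map of $G_R$, by the formula $F_i(y):=\min\big(R,\min_{y'}(F_i(y')+\|y-y'\|)\big)$. The same formula extends it to the cube $[-R,R]^n$. Rounding a fixed point of this extension shows that every nonexpansive self-map of $G_R$ has a point $y\in G_R$ such that $\|F(y)-y\|\leq1$.

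\begin{theorem}\label{th-fixed}
Suppose that there is a deterministic algorithm which, given an oracle for a nonexpansive self-map $F$ of $G_R$, finds $y\in G_R$ such that $\|F(y)-y\|\leq1$ with a number of bit operations polynomial in $n$ and $\log R$. Then, linear programming can be solved in strongly polynomial time.
\end{theorem}

\begin{proof}
By Theorem~\ref{th-reduction} and the proof of Theorem~\ref{th-main}, it suffices to solve the sign problem in a time polynomial in $n$ and $\log D$. Let $R:=D+2$. We run the fixed point algorithm, and we build the map along the way.

When the value at a new point $y$ is requested, we query the sign oracle at $y$ and obtain $\sigma$. We let $\Phi_i(y)$ be the point closest to $y_i+8\sigma_i$ in the interval
\[
\Big[\max_{y'}\big(\Phi_i(y')-\|y-y'\|\big)\,,\;\min_{y'}\big(\Phi_i(y')+\|y-y'\|\big)\Big]\;,
\]
where $y'$ ranges over the points already treated. By induction, this interval is not empty and $\Phi$ is nonexpansive. We return the vector $F(y)$ obtained by truncating the entries of $\Phi(y)$ to $[-R,R]$. These answers are those of some nonexpansive self-map of $G_R$, so the algorithm stops in polynomial time at a point $y^*$. We treat $y^*$ too, if this has not been done. The algorithm is correct for every extension of the answers, so $\|F(y^*)-y^*\|\leq1$. We output $+1$ where $y^*_i>0$, and $-1$ elsewhere.

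Let $v$ be a primal witness of spread at most $D$, and for $i\in\supp v$, define the nonexpansive function
\[
f_i(y):=v_i-\max_j(v_j-y_j)+8\;.
\]
At a treated point, we have $f_i(y)\leq y_i+8\sigma_i$. Indeed, this is obvious if $\sigma_i=+1$, and it follows from $i\notin K(v-y,16)$ if $\sigma_i=-1$. If $\Phi_i\geq f_i$ at the previous points, the right end of the above interval is also at least $f_i(y)$. By induction, $\Phi_i\geq f_i$ at all the treated points.

Let $j$ attain the maximum of $v-y^*$. Then $\Phi_j(y^*)\geq y^*_j+8$, while $F_j(y^*)\leq y^*_j+1$. This forces $y^*_j\geq R-1$. For all $i\in\supp v$, we deduce that $y^*_i\geq y^*_j+v_i-v_j\geq R-1-D>0$. The construction is symmetric under the change of all signs, so $y^*_i<0$ on the support of every dual witness of spread at most $D$.
\end{proof}

\begin{remark}
The hypothesis of Theorem~\ref{th-fixed} concerns an algorithm which accesses the map through an oracle. We do not know whether a polynomial algorithm for explicitly given mean payoff games would be enough.
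\end{remark}

\end{document}
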